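\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\m}{\mathfrak m}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\md}{\operatorname{mod}}
\newcounter{pg}[section]
\renewcommand{\thepg}{\thesection.\arabic{pg}}
\newcommand{\pg}[2]{\par\medskip\noindent\refstepcounter{pg}\label{#2}{\bf \thepg.\ #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\em Proof.}\ }
\newcommand{\fin}{\hfill$\diamondsuit$\par}

\begin{document}

\title[Series of bounded modality]{Series of Complete Intersection Singularities\\ of Bounded Modality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 32S05; Secondary 14B05, 32S15, 58K40}
\keywords{isolated complete intersection singularity, contact modality, series of singularities, non-isolated singularity, Milnor number}

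\begin{abstract}
We prove that for fixed $n>p$ and $m$, the isolated complete intersection singularities $(\C^n,0)\to(\C^p,0)$ of contact modality at most $m$ belong to finitely many series. Each infinite series comes from a germ which is singular along a curve, with transversal types $A_1$ or $A_2$. These are exactly the non-isolated germs of finite modality. A member of the series has a plane curve singularity of type $A$, $E$ or $J$ attached to each branch of the curve. These types determine its Milnor number and its $\mu$--constant deformation class. Conversely, the modality is bounded on every series.
\end{abstract}

\maketitle

\noindent{\sc Introduction.}

\vspace{2mm}

The known lists of singularities of small modality are infinite, but they can be written down, because their members form finitely many series such as $A_k$, $D_k$ and $T_{a,b,c}$. Arnold observed that the series are related to non-isolated singularities \cite{A1}, and he asked for an objective definition of a series \cite[Problem 1975--17]{A2}. Such a definition should explain whether the finiteness seen in the lists holds for every modality.

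We answer this question for isolated complete intersection singularities (ICIS) of positive dimension, classified up to contact equivalence, that is, up to isomorphism. Here finiteness was known in modality $0$ and $1$, from the lists of Giusti \cite{Gi} and Wall \cite{W}. We define series and prove that {\em a set of germs has bounded modality if and only if it is contained in finitely many series} (Theorem \ref{main}). Inside a series, the $\mu$--constant deformation class depends only on finitely many integers, and the Milnor number is an affine function of them.

The classification of functions up to right equivalence suggests that only non-isolated germs of transversal type $A_1$ should occur. For contact equivalence this is not so. The transversal type $A_2$ occurs as well, and each branch of this type contributes two integer parameters. No other type occurs.

In Section \ref{s1} we prove this restriction on the transversal types. In Section \ref{s2} we attach to a germ which satisfies it a finite amount of polynomial data, called a frame. A frame reduces all the perturbations of high order to plane curves $u^2+b(t)$ and $u^3+a(t)u+b(t)$. In Section \ref{s3} we define a series as a connected family of frames, and obtain the finiteness from a compactness property of the space of power series.

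\section{Preliminaries about modality and series}\label{s1}

\subsection*{Complete intersections.}

\pg{}{not}
Fix integers $n>p\geq 1$. Let $\cO=\C[[x_1,\dots,x_n]]$, with maximal ideal $\m$. By a {\em germ} we mean an element $g=(g_1,\dots,g_p)$ of $\m\cO^p$. Let $I_g$ be the ideal generated by its components, and set
$$T^1(g)=\cO^p\Big/\Big(I_g\cO^p+\sum_j\cO\,\partial_jg\Big),\qquad \tau(g)=\dim T^1(g).$$
The support $\Sigma(g)$ of $T^1(g)$ is the singular locus. The germ is an ICIS if $\tau(g)<\infty$; smooth germs are included. An ICIS is finitely determined, hence contact equivalent to a polynomial germ. Its Milnor number is denoted by $\mu(g)$. For the other germs we put $\mu(g)=\infty$. The tangent space of the contact orbit of $g$ is $I_g\cO^p+\sum_j\m\,\partial_jg$. Our general reference is \cite{Lo}.

\pg{}{facts}
We will use two classical results.

(a) {\em The L\^e--Greuel formula} \cite[Chapter 5]{Lo}. If $h=(h_1,\dots,h_q)$ and $h'=(h_1,\dots,h_{q-1})$ are ICIS, then $\mu(h)+\mu(h')$ is the colength of the ideal generated by $I_{h'}$ and the $q\times q$ minors of $dh$.

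(b) Consider a $p\times q$ matrix, $q\geq p$, over a Cohen--Macaulay local ring $R$. Assume that its ideal $J$ of maximal minors has codimension $q-p+1$. Then $R/J$ is Cohen--Macaulay \cite{EN}. If $R/J$ has finite length, then the cokernel of the matrix has the same length \cite{BR}.

\pg{Definition.}{mueq}
{\em Two ICIS are $\mu$--equivalent if they are joined by a path of germs, continuous in each Taylor coefficient, along which $\mu$ is constant.}

\subsection*{Modality.}

\pg{Definition.}{moddef}
Let $J^\ell=\m\cO^p/\m^{\ell+1}\cO^p$. For an irreducible closed set $Z\subset J^\ell$, let $c(Z)$ be the codimension in $J^\ell$ of the contact orbit of a general point of $Z$. The {\em modality} of a germ $g$ is
$$\md(g)=\sup\,\{\,c(Z)-\codim Z\ :\ \ell\geq1,\ j^\ell g\in Z\subset J^\ell\,\}.$$

If $Z$ is invariant, then $c(Z)-\codim Z$ is the codimension of a general orbit in $Z$. Replacing $Z$ by the closure of its saturation does not decrease this number. Thus for an ICIS we have the usual contact modality.

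Let $B_{\ell,m}\subset J^\ell$ be the union of all $Z$ with $c(Z)-\codim Z>m$. It is a finite union of components of the closed sets $\{\mbox{orbit codimension}\geq c\}$. Hence it is closed and invariant, and $\md(g)\leq m$ if and only if $j^\ell g\notin B_{\ell,m}$ for all $\ell$.

A {\em cylinder} is the preimage in $\m\cO^p$ of a constructible subset of some $J^\ell$. Its codimension is the codimension of that subset. The next fact is familiar from motivic integration (cf.\ \cite{DL}).

\pg{Lemma.}{compact}
{\em If the set $\{\md\leq m\}$ is covered by countably many cylinders, then it is covered by finitely many of them.}

\pf Its complement is a countable union of cylinders as well. Hence it is enough to show that a decreasing sequence $C_1\supset C_2\supset\cdots$ of non-empty cylinders has a common point. The images of the $C_i$ in $J^1$ are non-empty, constructible and decreasing. Since $\C$ is uncountable, they have a common point. Intersect all the $C_i$ with the fibre above this point, repeat the argument in $J^2$, and continue.\fin

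\pg{Example.}{a3}
Denote the coordinates by $\xi_1,\dots,\xi_{n-2},u,z$. We claim that
$$F_0=(\xi_1,\dots,\xi_{p-1},\ \xi_p^2+\dots+\xi_{n-2}^2+u^4)$$
{\em has infinite modality}. Fix $l\geq1$, and consider the family obtained by replacing $u^4$ by
$$\phi=u^4+a(z)u^2+b(z)u+c(z),\qquad \ord a\geq2l,\quad \ord b\geq 3l,\quad \ord c\geq 4l.$$
For a member of the family, $T^1=R/(\phi,\phi_z)$, where $R=\C[[u,z]]/(\phi_u)$ has the basis $1,u,u^2$ over $\C[[z]]$. Give $z$ and $u$ the weights $1$ and $l$, and let $R_s$ be the ideal of the elements of weight $\geq s$. Then $\dim R/R_{5l-1}=12l-3$. The elements $\phi,\phi_z$ lie in $R_{4l-1}$, so modulo $R_{5l-1}$ they are killed by $u$ and by $z^l$. Therefore $\dim T^1/\m^{5l}T^1\geq 10l-3$.

Let $Z\subset J^{5l}$ be the closure of the saturation of the family. It contains the jet of $F_0$, and $c(Z)\geq 10l-3-p$. The tangent directions of the family span a subspace of codimension at most $9l$ in $T^1$, hence $\codim Z\leq 9l+n$. Thus $\md(F_0)\geq l-3-n-p$ for every $l$.

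\subsection*{Stems.}

\pg{Definition.}{stem}
Let $\gamma(t)$ be a non-constant formal arc in $\Sigma(f)$. Choose linear coordinates such that $x_1(\gamma(t))\neq0$. The series $f(\gamma(t)+(0,y))$ in $y=(y_2,\dots,y_n)$ is a germ over the field $K=\C((t))$, called a {\em slice} of $f$. It has type $A_k$ if, over the algebraic closure of $K$, it is contact equivalent to
$$(\xi_1,\dots,\xi_{p-1},\ \xi_p^2+\dots+\xi_{n-2}^2+u^{k+1}).$$
{\em The germ $f$ is a stem if all its slices have type $A_1$ or $A_2$.}

The slices of a stem have isolated singularities, so $\dim\Sigma(f)\leq1$. An ICIS is a stem which has no slices.

\pg{Remark.}{lit}
Series attached to a one-dimensional singular locus have been studied by many authors. Iomdin \cite{Io} introduced the series $f+x_1^k$ for hypersurfaces, and computed its Milnor numbers; see also L\^e's treatment by polar curves \cite{Le}. Siersma \cite{Si} computed the monodromy. The word ``stem'' comes from the work of Mond \cite{Mo} and Pellikaan \cite{Pe}. For functions it refers there to the transversal type $A_1$, so our usage is wider. Schrauwen \cite{Sch} defined topological series of plane curves by splicing along the multiple components of a non-reduced curve. These works begin with a non-isolated singularity. We begin with a bound on the modality, and have to find the non-isolated singularities.

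\pg{Lemma.}{adj}
{\em Let $\Omega$ be the orbit of $A_3$ in the space of $4$--jets of maps $(\C^{n-1},0)\to(\C^p,0)$. Every singular jet which is not of type $A_1$ or $A_2$ lies in $\overline\Omega$.}

\pf If the differential has rank $p-1$, then the germ reduces to a hypersurface singularity. Either this is of type $A_k$ with $3\leq k\leq\infty$, or its Hessian has corank at least two. In both cases it is adjacent to $A_3$.

If the rank is smaller, we can assume after a small perturbation that it is $p-2$. The germ reduces to a pair $(h_1,h_2)$ of functions of order $\geq2$ in at least two variables $u,v,\dots$. A pencil of quadratic forms has a degenerate member, so we can assume that $u$ does not occur in the quadratic part of $h_2$. After another perturbation, the coefficient $a$ of $u^2$ in $h_1$ is non-zero. Let $b$ be the coefficient of $u^3$ in $h_2$, and consider
$$(h_1+\epsilon v,\ h_2+\epsilon\,ba^{-1}uv),\qquad\epsilon\neq0.$$
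The first equation gives $v=-au^2/\epsilon+\cdots$. After this substitution, the second function has no $u$ in its quadratic part, and no term $u^3$. So we are in the first case.\fin

\pg{Theorem.}{finstem}
{\em A germ of finite modality is a stem.}

\pf Assume that $\md(f)\leq m$. By (\ref{a3}) we have $j^\ell F_0\in B_{\ell,m}$ for some $\ell$. A germ $F(y,z)$ with $F(0,z)=0$ defines an arc $z\mapsto j^4F(\cdot,z)$. If this arc lies in $\Omega$, then it lifts to the contact group. As $A_3$ is $4$--determined, also with parameters, $F$ is then equivalent to $F_0$. By Kolchin's theorem \cite[Chapter IV]{Ko}, the arc space of an irreducible variety in characteristic zero is irreducible. So the arcs in $\Omega$ are dense among the arcs in $\overline\Omega$. Hence $j^\ell F\in B_{\ell,m}$ whenever the arc lies in $\overline\Omega$. This remains valid over any extension field of $\C$.

Suppose that the slice of $f$ at $\gamma$ is not of type $A_1$ or $A_2$. By (\ref{adj}), its $4$--jet is a $K$--point of $\overline\Omega$. Replacing $t$ by $t+z$, we see that the above applies to $F(y,z)=f(\gamma(t+z)+(0,y))$. Here $(y,z)$ are formal coordinates at the point $\gamma(t)$. Thus the $\ell$--jet of $f$ at $\gamma(t)$ lies in $B_{\ell,m}$. Its coefficients belong to $\C[[t]]$, and for $t=0$ we get $j^\ell f\in B_{\ell,m}$. This is a contradiction.\fin

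\section{A frame associated with a stem}\label{s2}

We write $x=(x_1,x'')$ and $g=(g',g_p)$. Let $J(g)$ be the ideal of the $p\times p$ minors of $\partial g/\partial x''$.

\subsection*{Charts.}

\pg{Definition.}{chart}
Let $\xi=(\xi_1,\dots,\xi_{n-1})$ and $u=\xi_{n-1}$. A {\em chart} of type $k\in\{1,2\}$ and degree $d\geq 1$ consists of a substitution $\psi$:
$$x_1=t^d,\qquad x''=\gamma(t)+L(t)\,(\xi+\kappa(t)u^2),$$
and of a matrix $M(t)$. The entries of $\gamma,L,\kappa,M$ are Laurent polynomials, and $x''$ has entries in $t\,\C[\xi,t]$. We require that $L\in GL_{n-1}(K)$ and $M\in GL_p(K)$, that $\kappa_j=0$ for $j\geq p$, and that the last column of $M$ is $(0,\dots,0,t^{-w})$ for some integer $w$. In particular, $\xi\mapsto x''$ is a polynomial automorphism over $K$.

The chart is {\em adapted} to a germ $g$ if $G=M\cdot(g\circ\psi)$ has no pole at $t=0$, and
\begin{equation}\label{nf}
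G\equiv\Big(\xi_1,\dots,\xi_{p-1},\ \sum_{j=p}^{n-2}t^{\epsilon_j}\xi_j^2+u^{k+1}\Big)\pmod{t^2}
\end{equation}
for some $\epsilon_j\in\{0,1\}$.

\pg{The plane curve of a chart.}{curve}
Assume that the chart is adapted to $g$. For $j\geq p$, let $J_j$ be the Jacobian determinant of $G$ with respect to $\xi_1,\dots,\xi_{p-1},\xi_j$. By (\ref{nf}), the equations
$$G'=0,\qquad t^{-\epsilon_j}J_j=0\quad(p\leq j\leq n-2)$$
define a smooth formal surface $Y$ with coordinates $(u,t)$. Set $\phi=G_p|_Y$. Then $\phi(u,0)=u^{k+1}$.

There is a unique row vector $\lambda=(\lambda_1,\dots,\lambda_{p-1},1)$ over $\C[[u,t]]$ such that $\lambda\cdot\partial G/\partial\xi_j=0$ on $Y$ for $j<p$. By the equations of $Y$, this holds for all $j\leq n-2$. Differentiating $G|_Y=(0,\phi)$, we obtain
\begin{equation}\label{env}
\phi_u=\lambda\cdot\partial_uG,\qquad \phi_t=\lambda\cdot\partial_tG\qquad\mbox{on }Y.
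\end{equation}
Hence, for $t\neq0$, the ideal $I_{g'}+J(g)$ defines in the chart the subscheme $\{\phi_u=0\}$ of $Y$. Moreover, $g_p=t^w\phi$ on $Y$.

Weierstrass preparation and a translation of $u$ bring $\phi$ to a unique form
$$u^2+b(t)\quad(k=1),\qquad u^3+a(t)u+b(t)\quad(k=2).$$
We set $\alpha=b$ and $\Delta=b$ in the first case, and $\alpha=(b,a)$ and $\Delta=4a^3+27b^2$ in the second. Then
\begin{equation}\label{disc}
\dim\C[[u,t]]/(\phi,\phi_u)=\ord\Delta=\mu(\phi)+k.
\end{equation}

\pg{Definition.}{type}
{\em The type of $\phi$ is the number $D=\ord\Delta$ if $k=1$, and the pair $(\delta,D)$, with $\delta=\min(3\ord a,2\ord b)$, if $k=2$.}

In Arnold's notation \cite{A1}, the curve is $A_{D-1}$ if $k=1$. If $k=2$ and $\delta\geq 8$, it is $J_{l,j}$ for $(\delta,D)=(6l,6l+j)$, and $E_{D-2}$ otherwise.

\subsection*{Frames.}

\pg{The polar algebra.}{polar}
Assume that $(g,x_1)$ and $(g',x_1)$ are ICIS, and let $\nu$ be the sum of their Milnor numbers. Set $A=\cO/(I_{g'}+J(g))$. By (\ref{facts}a), $\dim A/x_1A=\nu$. Hence, by (\ref{facts}b), $A$ is a free $\C[[x_1]]$--module of rank $\nu$. Let $\chi_g(v)$ be the characteristic polynomial of the multiplication by $g_p$ on $A$. Again by (\ref{facts}a),
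\begin{equation}\label{lg}
\mu(g)+\mu(g,x_1)=\dim A/g_pA=\ord_{x_1}\chi_g(0).
\end{equation}
If $g$ is not an ICIS, then all three terms are infinite.

We have $\m^{\nu e}A\subset x_1^eA$ for every $e\geq 1$. By Nakayama's lemma and finite determinacy, the assumption above, the numbers $\nu$ and $\mu(g,x_1)$, and $\chi_g$ modulo $x_1^e$ depend only on the $(\nu e+2)$--jet of $g$.

\pg{Definition.}{frame}
A {\em frame} consists of positive integers $e,N,W,N'$, a polynomial germ $P$, charts $(\psi_i,M_i)$ adapted to $P$ for $1\leq i\leq r$ (where $r\geq0$), and polynomials $q_{ijl}\in\m^{N+1}$ for $0\leq j<k_i$, $0\leq l<d_i$. Put $\rho=\sum_id_ik_i$. We require the following.

\smallskip
(F1) $(P,x_1)$ and $(P',x_1)$ are ICIS, and the coefficient of $v^\rho$ in $\chi_P$ has order $e_0<e$.

(F2) The Puiseux series $\gamma_i(\zeta x_1^{1/d_i})$, where $1\leq i\leq r$ and $\zeta^{d_i}=1$, are distinct modulo $x_1^e$. In the $i$-th chart $x''\equiv\gamma_i$ modulo $x_1^e$, and $w_i\geq ed_i$.

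(F3) In the $i'$-th chart, modulo $x_1^{W+2}$, the function $t^{-w_{i'}}q_{ijl}$ is $x_1^Wt^lu^j$ if $i'=i$, and zero otherwise.

(F4) $\alpha_i(P)\equiv0$ modulo $x_1^W$ for every $i$.

(F5) $N\geq\nu e+2$ and $N'\geq N$. If $s_i$ is the order of the pole of $M_i$, then $N\geq s_i+2$ and $N'\geq s_i+d_iW$.

\smallskip\noindent
For $c=(c_{ijl})\in\C[[x_1]]^\rho$, write $c\cdot q=(0,\dots,0,\sum c_{ijl}q_{ijl})$. The germs {\em carried by the frame} are the germs
\begin{equation}\label{carried}
g=P+h+c\cdot q,\qquad h\in\m^{N'+1}\cO^p,\quad c\in\C[[x_1]]^\rho.
\end{equation}
They have the same $N$--jet as $P$. By (F5), the charts are adapted to them, and they satisfy (F1) with the same $e_0$. We denote their plane curves by $\phi_1,\dots,\phi_r$.

\pg{Theorem. -- Existence of frames.}{exist}
{\em After linear changes of the coordinates in the source and in the target, every stem $f$ is carried by a frame.}

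\pf {\em The coordinates.} By the local Bertini theorem \cite{Fl}, a general hyperplane through the origin is transversal to $\{f=0\}\setminus\Sigma(f)$ outside the origin. It contains no branch of $\Sigma(f)$. So we can assume that $(f,x_1)$ is an ICIS. For general coordinates in the target, $(f',x_1)$ is an ICIS too, and $f'$ is a submersion on the slices.

Let $(t^{d_i},\gamma_i(t))$ be primitive parametrizations of the branches of $\Sigma(f)$, and let $A_{k_i}$ be the types of the slices. Along a branch of $\operatorname{Spec}A$ on which $f_p=0$, the differential $df$ kills the tangent vector, and $dx_1$ does not. So $df$ has the same image as $\partial f/\partial x''$, and the branch lies in $\Sigma(f)$. Conversely, the $i$-th branch of $\Sigma(f)$ has multiplicity $k_i$ in $\operatorname{Spec}A$. Hence $0$ is a root of $\chi_f$ of multiplicity exactly $\rho$, and $e_0$ is finite. Let $\sigma$ bound the orders of the differences of the Puiseux series in (F2). Fix $e>\max(e_0,\rho\sigma)$.

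\smallskip
{\em The charts.} Let $F$ be the slice at one of the branches. Choose linear coordinates $\xi$ over $K$ in which the linear part of $F'$ is $\xi'=(\xi_1,\dots,\xi_{p-1})$. Remove the linear part of $F_p$ by subtracting a $K$--linear combination of the components of $F'$. Diagonalize the quadratic part of $F_p$ on $\{\xi'=0\}$, with the $u$--axis as its kernel if $k=2$. Then remove the term $u^2$ from $F'$ by a substitution $\xi\mapsto\xi+\kappa u^2$.

Give the weight $9$ to $\xi_1,\dots,\xi_{p-1}$, the weight $6$ to $\xi_p,\dots,\xi_{n-2}$, and the weight $12/(k+1)$ to $u$. Up to terms of higher weight,
$$F'=\xi',\qquad F_p=\sum_{j=p}^{n-2}\beta_j\xi_j^2+\beta u^{k+1}.$$
The coefficients $\beta_j,\beta\in K$ are non-zero, since the type is $A_k$. Rescaling the variables, we achieve $\beta=t^{w_0}$ and $\beta_j=t^{w_0+\epsilon_j}$.

Now multiply each variable by $t^{E\cdot\mathrm{weight}}$, and divide $F'$ by $t^{9E}$ and $F_p$ by $t^{w_0+12E}$. Before this step, the order of the pole of a coefficient was bounded by a constant times the degree $s$ of its monomial. A monomial of higher weight gains at least $E\max(1,4s-12)$ in order. Hence (\ref{nf}) and (F2) hold for large $E$. They still hold after we truncate $\gamma,L,\kappa,M$ at a sufficiently high order. The branch of $\Sigma(f)$ is then a curve $\xi=\xi(t)$ through the origin of the chart. On it $\phi$ has a root of multiplicity $k+1$. Therefore $\alpha_i(f)=0$ for all $i$. Fix $N$ as in (F5).

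\smallskip
{\em The polynomials $q_{ijl}$.} We work over the field of Puiseux series in $x_1$. Each pair $(i,\zeta)$ gives a conjugate chart, with $t=\zeta x_1^{1/d_i}$. The order of a polynomial in such a chart is the least order of its coefficients as a polynomial in $\xi$.

Take a general linear form in $x''$. Let $\Lambda_{i\zeta}$ be the Lagrange interpolation polynomial in this form which is $1$ at the point $\gamma_i(\zeta x_1^{1/d_i})$, and $0$ at the other points listed in (F2). Since $e>\rho\sigma$, the polynomial $\Lambda_{i\zeta}-1$ has positive order in its own chart, and $\Lambda_{i\zeta}$ has positive order in the others. If we replace $\Lambda_{i\zeta}$ by $1-(1-\Lambda_{i\zeta}^s)^s$, with $s$ large, these orders become as large as we wish.

In the chart $(i,\zeta)$, the function $t^{w_i+l}u^j$ is a polynomial in $x''$. Multiply it by $\Lambda_{i\zeta}$ and sum over $\zeta$. The result is Galois invariant, so its coefficients lie in $\C((x_1))$. Multiply it by $x_1^W$, with $W$ large, and truncate the coefficients. We obtain $q_{ijl}\in\m^{N+1}$ satisfying (F3).

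\smallskip
Finally, fix $N'$ as in (F5), and let $P$ be the $N'$--jet of $f$. Adding an element of $\m^{N'+1}\cO^p$ to a germ does not change $\phi_i$ modulo $t^{N'-s_i}$. Hence (F4) follows from $\alpha_i(f)=0$.\fin

\subsection*{Some properties of frames.}

\pg{}{inv}
By the {\em discrete data} of a frame we mean all the integers occurring in (\ref{chart}) and (\ref{frame}), the number $\mu(P,x_1)$, the orders of $\det L_i$ and $\det M_i$, and a bound on the degrees and the orders of the poles of all the polynomials involved. The first property below is a formula of L\^e--Iomdin type.

\pg{Proposition. -- The Milnor number.}{milnor}
{\em There is an integer $\mu_0$, depending only on the discrete data, such that every germ carried by the frame satisfies}
$$\mu(g)=\mu_0+\mu(\phi_1)+\dots+\mu(\phi_r).$$

\pf The roots of $\chi_g$ are the values of $g_p$ at the points of $\operatorname{Spec}A$ over the field of Puiseux series, counted with multiplicities. By (\ref{curve}), the conjugate chart $(i,\zeta)$ contributes $k_i$ points, namely the critical points of $\phi_i(\cdot,t)$. By (F2), different conjugate charts give different points, and the corresponding $\rho$ roots have order $\geq e$. By (\ref{disc}), the sum of their orders is $\sum_i(k_iw_i+\mu(\phi_i)+k_i)$.

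Modulo $x_1^e$ and up to sign, the coefficient of $v^\rho$ in $\chi_g$ is the product of the remaining roots. By (F1), this product has order $e_0$. Now use (\ref{lg}).\fin

\pg{Proposition. -- Independence of the plane curves.}{indep}
{\em Set $\cA=\bigoplus_i t^{d_iW}\C[[t]]^{k_i}$. For fixed $h$ in {\rm(\ref{carried})}, the map
$$c\longmapsto(\alpha_1(g),\dots,\alpha_r(g))$$
is a bijection $\C[[x_1]]^\rho\to\cA$. It induces an isomorphism of varieties modulo each power of $x_1$. For fixed discrete data, these isomorphisms and their inverses depend continuously on $h$ and on the frame.}

\pf Put $\eta_{ij}=x_1^W\sum_lc_{ijl}t^l$. The map $c\mapsto\eta$ is a linear isomorphism onto $\cA$. By (F3), adding $c\cdot q$ changes only the last component of $G$. In the $i$-th chart it adds
$$\sum_j\eta_{ij}u^j+x_1\sum\theta_{i'j'l'}R_{i'j'l'}(\xi,t),\qquad \theta=x_1^{W+1}c,$$
where the $R_{i'j'l'}$ are polynomials. Regard $\eta$ and $\theta$ as independent variables. The first sum does not enter $J_p,\dots,J_{n-2}$, and the second term is divisible by $t$. So the construction (\ref{curve}) can be performed with these parameters. For $t=\theta=0$ it gives $u^{k_i+1}+\sum_j\eta_{ij}u^j$. Therefore
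$$\alpha_i=\eta_i+\Psi_i(t,\eta_i,\theta),$$
where the components of $\Psi_i$ are power series in the ideal $(t,\theta)$.

By (F4) and (F5), $\Psi(t,0,0)=\alpha(P+h)$ lies in $\cA$. Measure all the orders in powers of $x_1$, so that they are rational numbers. If $\eta$ is changed by an element of order $s$, then $\theta$ changes by an element of order at least $\lfloor s\rfloor+1$. Hence $\Psi$ changes by an element of order greater than $s$. Thus each coefficient of $\alpha$ is the corresponding coefficient of $\eta$ plus a polynomial in the coefficients of lower order. These polynomials depend polynomially on the coefficients of $h$ and of the frame. All the statements follow.\fin

\pg{Proposition. -- The Tjurina number.}{tjurina}
{\em Every germ carried by the frame satisfies $\tau(g)\leq\sum_i\tau(\phi_i)+C$, where $C$ depends only on the discrete data.}

\pf The letter $C$ denotes various constants of this kind. By (\ref{milnor}), we can assume that $g$ is an ICIS. Set
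$$T=\cO^p\Big/\Big(I_g\cO^p+\sum_{j\geq2}\cO\,\partial_jg\Big),\qquad B_i=\C[[u,t]]/(\phi_i,\partial_u\phi_i).$$
Then $\tau(g)=\dim T-\dim\cO\,\partial_1g$, the last module being taken in $T$. By (\ref{facts}b), (\ref{lg}), (\ref{milnor}) and (\ref{disc}), we have $\dim T\leq\sum_i\dim B_i+C$.

For a sufficiently large constant $C_0$, consider the $\cO$--linear maps
$$\cO^p\to B_i,\qquad H\mapsto t^{C_0}\lambda\cdot M_i\,(H\circ\psi_i)|_Y.$$
By (\ref{env}) and the chain rule, they kill $I_g\cO^p$ and $\partial_2g,\dots,\partial_ng$, and they send $\partial_1g$ to $d_i^{-1}t^{C_0-d_i+1}\partial_t\phi_i$.

The elements $t^lu^j$, with $l<d_i$ and $j<k_i$, generate $B_i$ over $\C[[x_1]]$. By (F3) and Nakayama's lemma, the image of $\cO$ in $\prod_iB_i$ contains $\prod_it^{w_i}x_1^WB_i$. Every $\C[[t]]$--submodule of $B_i$ has at most two generators, so multiplication by $t$ lowers its dimension by at most two. Consequently
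$$\dim\cO\,\partial_1g\geq\sum_i\dim(\partial_t\phi_i)B_i-C.$$
Since $\tau(\phi_i)=\dim B_i/(\partial_t\phi_i)$, the result follows.\fin

\section{The series of bounded modality}\label{s3}

The frames with fixed discrete data form a constructible subset of a finite-dimensional affine space. Indeed, each requirement in (\ref{chart}) and (\ref{frame}) is a constructible condition on finitely many coefficients. In particular, this set has finitely many path components.

\pg{Definition.}{series}
{\em Let $S$ be one of these path components. The series defined by $S$ is the set of those germs which, after linear changes of the coordinates in the source and in the target, are carried by a frame in $S$.}

\pg{Theorem.}{main}
{\em Fix $n>p\geq1$.

\smallskip
{\rm(a)} For every $m$, the germs of modality at most $m$ belong to finitely many series.

{\rm(b)} The modality is bounded on every series. A germ has finite modality if and only if it is a stem.

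{\rm(c)} Two ICIS of the same series are $\mu$--equivalent, provided that their plane curves $\phi_i$ have the same types for $i=1,\dots,r$. The difference $\mu(g)-\sum_i\mu(\phi_i)$ is constant on the ICIS of a series.

{\rm(d)} For each series there are a stem $f$, whose singular locus has $r$ branches, and polynomials $q_1,\dots,q_\rho$, such that every ICIS of the series is $\mu$--equivalent to a germ}
$$\big(f_1,\dots,f_{p-1},\ f_p+c_1(x_1)q_1+\dots+c_\rho(x_1)q_\rho\big).$$

A series with $r=0$ lies in a single $\mu$--class; these are the exceptional families. In general the types are given by $\sum_ik_i$ integers, each of which is at most $\mu(g)$ plus a constant. Hence (a) and (c) give:

\pg{Corollary.}{count}
{\em For fixed $n,p,m$, the number of $\mu$--classes which contain an ICIS of modality $\leq m$ and Milnor number $\leq\mu$ is bounded by a polynomial in $\mu$.}

\subsection*{Examples.}

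\pg{Example.}{e1}
The stem $xyz$ has three branches of type $A_1$. It gives the series $T_{a,b,c}$, with equations $xyz+x^a+y^b+z^c$. The stem $x^2+y^2z$ gives the series $D_k$. Its slice $x^2+ty^2$ explains the exponents $\epsilon_j$ in (\ref{nf}).

\pg{Example.}{e2}
The stems $x^3$ and $x^3y$ in two variables, and $x^3+yz^2$ in three variables, have one branch of type $A_2$. They give Arnold's series $E$ and $J$, $Z$, and $Q$ respectively. By (\ref{main}b), the contact modality is bounded on each of them. The right modality is not: for $J_{l,0}$ it is $l-1$ \cite{A1}.

\pg{Example.}{e3}
The pair $(x^2+y^2,\,yz)$ defines a space curve with the $z$--axis as a double component. Its slice has type $A_1$. This is the stem of Giusti's simple curves $(x^2+y^2+z^k,\,yz)$ \cite{Gi}.

\subsection*{Proof of the theorem and final remarks.}

\pg{Proof of (a).}{pa}
The germs carried by a frame form the preimage of an affine subspace of $J^{N'}$. By Chevalley's theorem, the union of the series with given discrete data is a cylinder. There are countably many discrete data. By (\ref{finstem}) and (\ref{exist}), these cylinders cover the set $\{\md\leq m\}$. By (\ref{compact}), finitely many of them are enough, and each of them is a finite union of series.\fin

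\pg{Proof of (b).}{pb}
Set $\omega(\alpha)=\ord b$ if $k=1$, and $\omega(\alpha)=\ord(3\dot ab-2a\dot b)$ if $k=2$, where the dot denotes $d/dt$. Then $\tau(\phi)\leq\omega(\alpha)$. For $k=2$ this holds because the Tjurina algebra is generated over $\C[[t]]$ by $1$ and $u$, which satisfy $3b+2au=\dot b+\dot au=0$.

We claim that $\{\omega\geq s\}$ has codimension at least $s$ in $\C[[t]]^k$. This is clear for $k=1$, and also on the part where $\ord a+\ord b\geq s$. For the remaining part, fix $\ord a$ and $\ord b$, and notice that
$$3\dot ab-2a\dot b=ab\,\frac{d}{dt}\log(a^3/b^2).$$
So $a^3/b^2$ has to be a unit, constant modulo $t^{s-\ord a-\ord b+1}$. This imposes $s-\ord a-\ord b$ further independent conditions, which proves the claim.

Let $V$ be the affine space of the germs carried by a frame. By the claim, (\ref{tjurina}) and (\ref{indep}), the set $\{\tau\geq s\}$ has codimension at least $s-C$ in each of the subspaces $\{h=\mathrm{const}\}$. Hence it has codimension at least $s-C$ in $V$.

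Take $g\in V$ and an irreducible closed set $Z\subset J^\ell$ containing $j^\ell g$. All the germs above $Z$ satisfy $\tau\geq c(Z)-n$. Those which lie in $V$ form a non-empty set, whose codimension in $V$ is at most $\codim Z$. Therefore $\codim Z\geq c(Z)-n-C$, that is, $\md(g)\leq n+C$. This is the first statement. The second follows from it, (\ref{exist}) and (\ref{finstem}).\fin

\pg{Proof of (c).}{pc}
First we verify that the set of the elements of $\cA$ with given finite types is path connected. It is enough to treat one chart. If $k=1$, or if $k=2$ and $D=\delta$, the set is the complement of a hypersurface in a linear space. If $D>\delta$, then $\delta=6l$ for some $l$, and the set is parametrized by
$$a=-3t^{4l-2l}\,y^2,\qquad b=2t^{3l}y^3+t^{D-3l}z,$$
where $y$ and $z$ are units of $\C[[t]]$. Indeed, $\Delta=27(b-2t^{3l}y^3)(b+2t^{3l}y^3)$, and we can choose the sign of $y$ so that the second factor has order $3l$.

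Now let $g_0=P_0+h_0+c_0\cdot q_0$ and $g_1=P_1+h_1+c_1\cdot q_1$ be ICIS with the same types, carried by two frames in $S$. Join the frames by a path in $S$, with parameter $s\in[0,1]$, and set $h_s=(1-s)h_0+sh_1$. Join $\alpha(g_0)$ to $\alpha(g_1)$ by a path $\alpha_s$ in $\cA$ with constant types. By (\ref{indep}), there is a unique $c_s$ such that
$$g_s=P_s+h_s+c_s\cdot q_s$$
satisfies $\alpha(g_s)=\alpha_s$. It is continuous in $s$, and by uniqueness it has the given values at the endpoints. By (\ref{milnor}), $\mu(g_s)$ is constant. Linear coordinate changes preserve the $\mu$--class, because $GL_n\times GL_p$ is connected. The statement about the Milnor numbers is (\ref{milnor}).\fin

\pg{Proof of (d).}{pd}
Fix a frame in $S$. By (\ref{indep}), there is a germ $f=P+c\cdot q$ with $\alpha(f)=0$. By (b) it is a stem. The proof of (\ref{milnor}) shows that the zero roots of $\chi_f$ are exactly those which come from the charts. So $\Sigma(f)$ has $r$ branches. By (\ref{indep}), the germs $f+c\cdot q$ realize every element of $\cA$, and we conclude by (c).\fin

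\pg{Final remarks.}{fr}

\smallskip
{\bf 1.} If $n-p\neq2$, then $\mu$--equivalent ICIS have the same topological type, by L\^e and Ramanujam \cite{LR} and Parameswaran \cite{Pa}. For surfaces in $\C^3$ this is the result of the recent preprint \cite{OAI}. In these cases (\ref{main}) and (\ref{count}) describe and count topological types as well.

\smallskip
{\bf 2.} The passage through non-isolated formal limits is similar to the proof of the ascending chain condition for log canonical thresholds on smooth varieties \cite{dFEM}. It gives no explicit bound for the number of series.

\smallskip
{\bf 3.} We do not claim that the modality is constant on a series, so the series in (\ref{main}a) may also contain germs of modality greater than $m$. The zero-dimensional case $n=p$ is not treated here.

\end{document}
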